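\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\uP}{\mathbf{Pic}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Algebraicity of $p$-adic local systems on proper rigid spaces}
\author{Claude}
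\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid space over a complete algebraically closed extension $K$ of $\Q_p$. We prove that a Zariski dense representation $\pi_1^{\et}(X)\to\SL_2(K)$ with non-nilpotent Higgs field comes from an algebraic curve, after a finite \'etale cover of $X$. In contrast to complex geometry, this needs no K\"ahler-type hypothesis.

If $X$ has projective reduction, we prove a structure theorem in every rank: on a very general fibre of the algebraic reduction, any representation is virtually a sum of twists by characters of representations with nilpotent Higgs field. Hence representations with almost simple monodromy and non-nilpotent Higgs field come from projective varieties. If such an $X$ has only constant meromorphic functions, we determine the image of the $p$-adic Hitchin morphism on representations.
\end{abstract}
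\maketitle

\section{Introduction}

Among the main applications of complex non-abelian Hodge theory are its factorisation theorems. A non-rigid Zariski dense $\SL_2$-local system on a projective manifold comes from an orbifold curve \cite{Sim91,CS}. A local system with semisimple monodromy group on a compact K\"ahler manifold virtually comes from a projective variety \cite{Zuo,CCE}. Nothing like this holds on arbitrary compact complex manifolds, as every finitely presented group is the fundamental group of one \cite{Tau}.

The $p$-adic theory has a wider range. Let $K|\Q_p$ be complete and algebraically closed, and let $X$ be \emph{any} connected smooth proper rigid space over $K$. Then every continuous representation $\rho:\pi_1^{\et}(X)\to\GL_n(K)$ has a canonical Higgs field $\theta_\rho$ \cite{RC,Heu25}. This raises the question which representations are gained by allowing non-algebraic spaces. In rank two, we show that none are gained among the Zariski dense ones with non-nilpotent Higgs field:

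\begin{Theorem}\label{t:rank2}
Let $X$ be any connected smooth proper rigid space over $K$. Let $\rho:\pi_1^{\et}(X)\to\SL_2(K)$ be continuous with Zariski dense image, and assume that $\theta_\rho$ is not nilpotent. Then there are a connected finite \'etale cover $X_1\to X$ and a surjective morphism $X_1\to C$ to a smooth projective curve of genus at least $2$ such that the restriction of $\rho$ to $\pi_1^{\et}(X_1)$ factors through $\pi_1^{\et}(C)$.
\end{Theorem}

In particular, a single such representation forces $X$ to carry non-constant meromorphic functions. The same holds in any rank if the monodromy is almost simple and the eigenvalues of $\theta_\rho$ span a line in the general cotangent space (Theorem~\ref{t:curve}).

\subsection{Higher rank}
Recall that $X$ has \emph{projective reduction} if it has a formal model with projective special fibre. This analogue of the K\"ahler condition \cite{Li,HL} does not imply algebraicity, as abeloid varieties of good reduction show. After a modification, any $X$ has an \emph{algebraic reduction}, that is, a fibration onto a projective variety of the largest possible dimension (\S\ref{s:reduction}).

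\begin{Theorem}\label{t:structure}
Let $X$ be connected, smooth and proper with projective reduction, and let $f:X\to Y$ be an algebraic reduction. Let $\rho:\pi_1^{\et}(X)\to\GL_n(K)$ be continuous, and let $r$ be the number of distinct eigenvalues of $\theta_\rho$ at a general point of $X$. Then a very general fibre of $f$ has a connected finite \'etale cover $F_1$ on which
\[
\rho|_{\pi_1^{\et}(F_1)}=\bigoplus_{i=1}^r\chi_i\otimes\rho_i,
\]
where the $\chi_i$ are characters and the $\rho_i$ are non-zero representations with nilpotent Higgs field.
\end{Theorem}

Thus in the non-algebraic directions, the eigenvalues of Higgs fields are entirely explained by the rank one theory of \cite{Heu24}. Call $\rho$ \emph{almost simple} if it is irreducible and the Zariski closure of its image is a connected almost simple algebraic group.

\begin{Theorem}\label{t:algebraic}
Let $X$ be connected, smooth and proper with projective reduction. Let $\rho$ be almost simple with non-nilpotent Higgs field. Then there are a modification $X_2$ of a connected finite \'etale cover of $X$ and a fibration $X_2\to Y$ onto a smooth projective variety such that the restriction of $\rho$ to $\pi_1^{\et}(X_2)$ factors through $\pi_1^{\et}(Y)$.

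If moreover $\rho$ has infinite image on the resolution of every positive-dimensional subvariety through a very general point, then $X$ is Moishezon.
\end{Theorem}

The characteristic polynomial of $\theta_\rho$ defines the $p$-adic Hitchin morphism of \cite{HeuM}. It takes values in the polynomials
\[
b=t^n+b_1t^{n-1}+\dots+b_n,\qquad b_i\in H^0(X,\Sym^i\Omega_X).
\]
In rank one it is surjective \cite[Theorem 1.2]{Heu24}. For the least algebraic spaces, we can now find its image in every rank:

\begin{Corollary}\label{c:hitchin}
Let $X$ be connected, smooth and proper with projective reduction, and assume that all meromorphic functions on $X$ are constant. Then $b$ comes from a representation of $\pi_1^{\et}(X)$ if and only if it is a product of linear factors on some finite \'etale cover of $X$.
\end{Corollary}

\subsection{Known results, and the role of the hypotheses}
Faltings constructed the $p$-adic Simpson correspondence for curves \cite{Fal}, and Heuer extended it to all smooth proper rigid spaces \cite{Heu25}. Its moduli-theoretic form is due to Heuer in rank one \cite{Heu24} and to Heuer--Xu for curves \cite{HX}. We refer to \cite{Bha} for a survey. For non-algebraic $X$, the representations have been described in rank one \cite{Heu24} and on abeloid varieties \cite{HMW}. In both cases the monodromy is abelian. We know of no earlier factorisation theorem for non-algebraic rigid spaces.

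Our statements are modelled on those of Simpson and Zuo. From their work \cite{Sim91,Sim93,Zuo} we take the idea of studying the one-forms on a spectral cover, their leaves and their Albanese map. The use of algebraic reductions follows Ueno \cite{Uen}.

\begin{Remark}\label{r:scope}
\begin{enumerate}
\item In Theorem~\ref{t:rank2}, the condition on $\theta_\rho$ can neither be dropped nor replaced by non-rigidity. There are families of Zariski dense representations that come from no projective variety at all (Example~\ref{e:schottky}).
\item We have not been able to remove the assumption of projective reduction in higher rank. It enters only through Proposition~\ref{p:albanese}, which says that all one-forms come from an abeloid variety. This uses the theorems of Li and Hansen--Li, and thereby Warner's representability theorem for the Picard functor \cite{War}. Theorems~\ref{t:rank2} and~\ref{t:curve} do not use these results.
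\end{enumerate}
\end{Remark}

\subsection{Poles of spectral projectors}
The complex theory rests on harmonic metrics. Our substitute is a Liouville theorem: on a connected proper space, a section of the $v$-bundle of a representation vanishes everywhere or nowhere.

We apply this to the projectors onto the generalised eigenspaces of $\theta_\rho$. These are meromorphic on a spectral cover, and for almost simple $\rho$ with at least two eigenvalues they must have poles. Poles occur only where the difference $\alpha$ of two eigenvalues vanishes. Along such a divisor, $\alpha$ has a formal primitive $g$. The key step is to cancel the worst pole of a projector $P$ exactly, by forming $g^mP^{\otimes k}$. In rank two, the Liouville theorem then shows that $g$ has no zeros besides the polar divisor. This makes that divisor a fibre of a map to a curve.

In higher rank, several forms $\alpha$ interact. The same cancellation now gives a purity theorem for the image of the polar divisor, and this allows us to integrate a single form on the Albanese image instead.

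\subsection*{Structure of the article}
Section~\ref{s:projectors} introduces spectral projectors, and Section~\ref{s:poles} contains the two results on their poles. Section~\ref{s:descent} treats descent of representations along fibrations. We prove Theorem~\ref{t:rank2} in Section~\ref{s:curves} and the results in higher rank in Section~\ref{s:higher}.

\subsection*{Notation}
Rigid spaces are taken over $\operatorname{Spa}(K,\O_K)$, and points are $K$-points. A \emph{proper manifold} is a connected smooth proper rigid space. We write $\pi_1=\pi_1^{\et}$, and all representations are continuous and $K$-linear. We fix roots of unity to trivialise Tate twists. A property holds at a general (very general) point if it holds outside finitely (countably) many proper closed analytic subsets.

We freely use the proper mapping theorem, Stein factorisation, GAGA, generic smoothness, generic base change, and resolution of singularities by blow-ups \cite{Tem}. An \emph{alteration} is a generically finite surjection of proper manifolds that is composed of finite morphisms and blow-ups. A \emph{modification} is an alteration of degree one.

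Holomorphic forms on a proper manifold are closed \cite[Theorem 13.3]{BMS}. A surjection of proper manifolds has open image on $\pi_1$, since the pullback of a connected finite \'etale cover has at most as many components as a general fibre.

\section{Spectral projectors}\label{s:projectors}

We begin by collecting what we need from $p$-adic non-abelian Hodge theory.

\subsection{The canonical Higgs field}
Let $X$ be a smooth rigid space of dimension $d$ and let $\nu:X_v\to X_{\et}$ be the projection. The following combines the local $p$-adic Simpson correspondence with geometric Sen theory.

\begin{Proposition}[{\cite{RC}, \cite[\S4]{Heu25}}]\label{p:sen}
Every $v$-vector bundle $V$ of rank $n$ on $X$ has a Higgs field $\theta_V:V\to V\otimes\Omega_X$ that is natural in $V$ and compatible with pullback to smooth rigid spaces. Moreover, $X$ has an \'etale cover by affinoids $U$ with toric coordinates $T_1,\dots,T_d$ such that $V$ has a basis on the associated $\Z_p^d$-cover $U_\infty\to U$ with the following properties.
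\begin{enumerate}
\item The standard generators of $\Z_p^d$ act on the basis by $\exp(\theta_j)$ for small commuting matrices $\theta_j\in M_n(\O(U))$. Up to a fixed normalising constant, $\theta_V=\sum_j\theta_j\,dT_j/T_j$.
\item The basis identifies $\nu_*V|_U$ with $\bigcap_j\ker\theta_j\subseteq\O_U^n$.
\end{enumerate}
\end{Proposition}

We call such a basis a \emph{frame}. Frames induce frames of duals, tensor products and determinants. In particular, $\theta_{\det V}=\tr\theta_V$.

A \emph{meromorphic section} $s$ of $V$ is a section of $\nu_*V\otimes\mathcal M_X$, where $\mathcal M_X$ is the sheaf of meromorphic functions. In a frame, $s$ is a vector of meromorphic functions, and by (2) it is holomorphic precisely where these are. Its polar set is therefore a divisor. The pole order along a component is the largest pole order of a coordinate, so it is multiplied by $k$ on passing to $s^{\otimes k}$. If $s$ is holomorphic, then the points at which it vanishes in the fibre of $V$ are the common zeros of its coordinates. They form a closed analytic subset.

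Now let $X$ be a proper manifold with universal pro-finite-\'etale cover $\widetilde X$. A representation $\rho$ of $\pi_1(X)$ defines a $v$-vector bundle $V_\rho$ by descent from $\widetilde X$, and $\theta_\rho$ is its Higgs field.

\begin{Lemma}\label{l:liouville}
Let $Z$ be a connected reduced proper rigid space over $X$. A section of $V_\rho$ on $Z$ that vanishes at one point vanishes at all points. If $Z$ is smooth, the sections are exactly the $\pi_1(Z)$-invariant vectors.
\end{Lemma}
\begin{proof}
For smooth $Z$, both claims follow from $\O(\widetilde Z)=K$, see \cite[\S3]{Heu24}. In general, apply this to resolutions of the irreducible components and use that $Z$ is connected.
\end{proof}

\subsection{Spectral covers}
At a point $x$, the commuting matrices $\theta_j(x)$ have joint eigenvalues in the cotangent space at $x$.

\begin{Definition}
The \emph{spectral rank} of $\rho$ is the dimension of the span of these eigenvalues at a general point. We call $\rho$ \emph{split} if
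\[
\det(t-\theta_\rho)=\prod_{i=1}^r(t-\omega_i)^{n_i}
\]
for distinct forms $\omega_i\in H^0(X,\Omega_X)$, its \emph{eigenforms}.
\end{Definition}

The spectral rank is zero if and only if $\theta_\rho$ is nilpotent. It is unchanged by alterations, since these are generically \'etale.

\begin{Lemma}\label{l:split}
Every representation becomes split on some alteration.
\end{Lemma}
\begin{proof}
In the total space of $\Omega_X^{\oplus n}$, consider the tuples $(\eta_1,\dots,\eta_n)$ with $\prod(t-\eta_i)=\det(t-\theta_\rho)$. This closed subspace is finite over $X$, because each coordinate is a root of a monic polynomial. It surjects onto $X$, because commuting matrices can be triangularised simultaneously. Resolve an irreducible component that dominates $X$.
\end{proof}

\begin{Lemma}\label{l:projectors}
Let $\rho$ be split. The projectors $P_1,\dots,P_r$ onto the generalised eigenspaces of $\theta_\rho$ are meromorphic sections of $\End(V_\rho)$. Each component of their polar sets lies in the zero locus of some $\omega_i-\omega_j$ with $i\neq j$.
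\end{Lemma}
\begin{proof}
In a frame, define the $P_i$ over the field of meromorphic functions. They commute with the $\theta_j$, so they are meromorphic sections. Choose locally a vector field $\xi$ for which the functions $\omega_i(\xi)$ are distinct. The Chinese remainder theorem for the polynomials $(t-\omega_i(\xi))^{n_i}$ expresses $P_i$ as a polynomial in $\theta_\rho(\xi)$. Thus $P_i$ is independent of the frame.

If the $\omega_i(x)$ are distinct, we can choose $\xi$ to separate them. These polynomials are then pairwise comaximal over $\O_{X,x}$, so $P_i$ is holomorphic at $x$.
\end{proof}

\section{The geometry of polar divisors}\label{s:poles}

Throughout this section, $X$ is a proper manifold and $V$ is the $v$-bundle of a representation of $\pi_1(X)$. We will later take $V=\End(V_\rho)$.

\subsection{Formal primitives}
A \emph{formal function} along a closed subspace is a function on the formal completion along it.

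\begin{Lemma}\label{l:primitive}
Let $D\subseteq X$ be a simple normal crossings divisor. Let $\alpha\in H^0(X,\Omega_X)$ pull back to zero on every component of $D$. Then there is a formal function $g$ along $D$ with $g|_D=0$ and $dg=\alpha$.
\end{Lemma}
\begin{proof}
Let $Z$ be a smooth closed subspace with ideal $I$. In characteristic zero, $d$ induces injections $I^j/I^{j+1}\to(I^{j-1}/I^j)\otimes\Omega_X$ for $j\geq1$. Hence a formal function along $Z$ that vanishes on $Z$ is determined by its differential.

Suppose first that $D$ is smooth. By uniqueness we may work locally, with coordinates $z,w_2,\dots,w_d$ such that $D=\{z=0\}$. The vector field $\xi=z\partial_z$ acts on $(z^j)/(z^{j+1})$ by $j$. So there is a formal function $g\in(z)$ with $\xi(g)=\alpha(\xi)$. The form $\beta=\alpha-dg$ satisfies $\beta(\xi)=0$, so $\beta=\sum b_jdw_j$. Its pullback to $D$ is zero, so $b_j\in(z)$. It is closed, so $\xi(b_j)=0$. Therefore $\beta=0$.

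In general, we obtain a primitive $g_i$ along each component $D_i$. By uniqueness, $g_i$ and $g_j$ agree on the completion along $D_i\cap D_j$. They therefore glue, by the exact sequences
\[
0\to\O/\textstyle(\prod_i z_i^N)\to\bigoplus_i\O/(z_i^N)\to\bigoplus_{i<j}\O/(z_i^N,z_j^N),
\]
in which $z_i$ is a local equation of $D_i$.
\end{proof}

The next argument is classical in complex geometry, compare \cite{Nee}.

\begin{Lemma}\label{l:function}
Let $E\neq0$ be an effective divisor on $X$. Assume that some formal function $g$ along its support generates $\O(-E)$. Then there is a morphism $\varphi:X\to\P^1$ with $\varphi^*(\infty)=jE$ for some $j\geq1$.
\end{Lemma}
\begin{proof}
Let $N>\dim H^1(X,\O)$. The elements $g^{-1},\dots,g^{-N}$ define global sections of $\O(NE)/\O$. Some non-trivial linear combination of them lifts to a section $\varphi$ of $\O(NE)$. If $g^{-j}$ is its highest term, then $\varphi$ generates $\O(jE)$ along $E$. Thus $\varphi$ and $1$ generate $\O(jE)$ everywhere.
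\end{proof}

\subsection{Poles along the leaves of one form}
The primitive in Lemma~\ref{l:primitive} usually has zeros outside $D$, as the exceptional divisor of a blow-up shows. For polar divisors this does not happen.

\begin{Proposition}\label{p:oneform}
Let $s$ be a meromorphic section of $V$ whose polar set is a non-empty simple normal crossings divisor. Assume that some $0\neq\alpha\in H^0(X,\Omega_X)$ pulls back to zero on all of its components. Then there is a non-constant morphism $X\to\P^1$ that maps the polar set to a finite set.
\end{Proposition}
\begin{proof}
Let $D=\bigcup D_j$ be a connected component of the polar set, and let $g$ be the primitive of $\alpha$ along $D$. Let $m_j\geq1$ be the pole order of $s$ along $D_j$, and let $k_j\geq1$ be the vanishing order of $g$. The latter is finite because $\alpha\neq0$. Choose $i$ for which $m_i/k_i$ is maximal, and set $m=m_i$ and $k=k_i$.

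Locally near $D$, represent $g$ by a holomorphic function modulo $\O(-ND)$, where $N>\max_j k_j$. With local equations $z_j$ of $D_j$, write
\[
g=u\prod_jz_j^{k_j},\qquad s=s_0\prod_jz_j^{-m_j}.
\]
Here $u$ and $s_0$ are holomorphic and do not vanish identically on any $D_j$. Then
\begin{equation}\label{eq:cancel}
g^ms^{\otimes k}=u^m\,s_0^{\otimes k}\prod_jz_j^{mk_j-km_j}
\end{equation}
is holomorphic, because all exponents are non-negative. The restriction $u|_D$ is independent of the representative of $g$. Hence the restrictions of \eqref{eq:cancel} glue to a section of $V^{\otimes k}$ on $D$.

The exponent of $z_i$ is zero, so this section is non-zero at a general point of $D_i$. By Lemma~\ref{l:liouville}, it vanishes nowhere on $D$. Consequently $u$ vanishes nowhere on $D$. This means that $g$ generates $\O(-\sum k_jD_j)$.

Lemma~\ref{l:function} now gives $\varphi:X\to\P^1$ with $\varphi^{-1}(\infty)=D$. The other connected components of the polar set are proper and avoid $D$, so $\varphi$ is constant on each of them.
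\end{proof}

\subsection{Purity of the image of the polar set}

\begin{Proposition}\label{p:purity}
Let $\Phi:X\to S$ be a surjective morphism to an irreducible reduced proper rigid space. Let $s$ be a meromorphic section of $V$ with polar set $D$. Then no irreducible component of $\Phi(D)$ has codimension at least $2$ in $S$.
\end{Proposition}
\begin{proof}
By Stein factorisation, we may assume that $S$ is normal and that $\Phi$ has connected fibres. Suppose that $T$ is a component of codimension at least $2$. Choose a connected affinoid open $U\subseteq S$ that meets $T$ and no other component of $\Phi(D)$. Choose $0\neq g\in\O(U)$ vanishing on $T\cap U$.

Let $D_j$ be the irreducible components of $D\cap\Phi^{-1}(U)$. Let $m_j\geq1$ be the pole order of $s$ and $k_j\geq1$ the vanishing order of $g$ along $D_j$. As before, choose $i$ with $m_i/k_i$ maximal. Then
\[
\sigma=g^{m_i}s^{\otimes k_i}
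\]
is holomorphic on $\Phi^{-1}(U)$ and non-zero at some point $x\in D_i$.

The image of the zero locus of $\sigma$ is a closed analytic subset of $U$. It contains $\{g=0\}\setminus T$, because $s$ is holomorphic over the complement of $T$. Since $\{g=0\}$ has pure codimension one, this image contains all of $\{g=0\}$, and in particular $\Phi(x)$. So $\sigma$ has a zero on the connected proper fibre through $x$. This contradicts Lemma~\ref{l:liouville}.
\end{proof}

\section{Fibrations over projective varieties}\label{s:descent}

By a \emph{fibration} we mean a morphism $f:X\to Y$ from a proper manifold onto a normal projective variety with $f_*\O_X=\O_Y$. Its general fibre $F_y$ is a proper manifold. The arguments of this section are adaptations of standard complex ones.

\subsection{Descent of representations}
The image of any representation has a torsion-free open subgroup, namely its intersection with $1+p^2M_n(\O_K)$. An almost simple representation remains almost simple on open subgroups, since its Zariski closure is connected.

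\begin{Lemma}\label{l:descent}
Let $f:X\to Y$ be a fibration and let $\rho$ be a representation with image $\Gamma$.
\begin{enumerate}
\item For very general $y$, the group $N=\rho(\pi_1(F_y))$ is normal in $\Gamma$ and independent of $y$.
\item If $Y$ is smooth, $\Gamma$ is torsion-free and $N$ is finite, then $\rho$ factors through $\pi_1(Y)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The profinite group $\Gamma$ is metrisable, so it is the limit of a sequence of finite quotients $Q_k$. Let $X_k\to X$ be the corresponding connected covers, and let $X_k\to Y_k\to Y$ be the Stein factorisations. Then $Y_k$ is a normal projective variety on which $Q_k$ acts with quotient $Y$. Let $N_k\subseteq Q_k$ be the kernel of this action.

The points of $Y_k$ over $y$ are the connected components of the preimage of $F_y$. Their stabilisers are the conjugates of the image of $\pi_1(F_y)$ in $Q_k$. For general $y$ these stabilisers equal $N_k$. Hence $N=\varprojlim N_k$ for very general $y$, which proves (1).

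In (2) we have $N=1$, so $Y_k\to Y$ is a possibly ramified Galois cover with group $Q_k$. Let $\Delta\subseteq Y$ be a prime divisor. Choose a component of $f^*\Delta$ that dominates $\Delta$, and let $m$ be its multiplicity. Since $X_k\to X$ is \'etale, the ramification index of $Y_k\to Y$ along $\Delta$ divides $m$ for every $k$. The inertia group of $\Delta$ in $\Gamma$ is therefore finite, hence trivial. By purity of the branch locus, $Y_k\to Y$ is \'etale. The map $X_k\to X\times_YY_k$ of $Q_k$-torsors is then an isomorphism for every $k$.
\end{proof}

\begin{Corollary}\label{c:descent}
Let $f:X\to Y$ be a fibration with $Y$ smooth, and let $\rho$ be almost simple with torsion-free image. Assume that for very general $y$, some open subgroup of $\pi_1(F_y)$ acts reducibly. Then $\rho$ factors through $\pi_1(Y)$.
\end{Corollary}
\begin{proof}
Let $G$ be the Zariski closure of $\Gamma$. The closure of $N$ is normal in $G$, so it is finite or equal to $G$. In the second case every open subgroup of $N$ is Zariski dense in $G$ and acts irreducibly. So $N$ is finite.
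\end{proof}

\begin{Lemma}\label{l:vertical}
Let $f:X\to Y$ be a fibration. If $0\neq\alpha\in H^0(X,\Omega_X)$ pulls back to zero on the general fibre, then its zero locus does not dominate $Y$.
\end{Lemma}
\begin{proof}
Along a general fibre, $\alpha$ is a section of the conormal bundle, which is trivial. It therefore vanishes everywhere or nowhere on this fibre.
\end{proof}

\subsection{The algebraic reduction}\label{s:reduction}
Let $a(X)$ be the largest number of meromorphic functions on $X$ with generically independent differentials. If $a(X)=\dim X$, then $X$ is Moishezon.

A meromorphic function on an alteration $h:X'\to X$ is a root of its characteristic polynomial on $h_*\O_{X'}\otimes\mathcal M_X$. So it is algebraic over the field of meromorphic functions of $X$. Differentiating its minimal polynomial shows that $a(X')=a(X)$.

\begin{Definition}
An \emph{algebraic reduction} is a fibration $f:X\to Y$ with $\dim Y=a(X)$.
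\end{Definition}

One exists after a modification: resolve the map to $(\P^1)^{a(X)}$ given by independent functions, and take its Stein factorisation. A further modification makes $Y$ smooth. By maximality, every meromorphic function on $X$ has zero differential relative to $Y$, so it is constant on the general fibre.

\begin{Lemma}\label{l:fibre}
Let $f:X\to Y$ be an algebraic reduction, let $E$ be an effective divisor on $X$, and let $F$ be a very general fibre.
\begin{enumerate}
\item Every meromorphic function on $F$ with poles in $E\cap F$ is constant.
\item The image of $H^0(X,\Omega_X)\to H^0(F,\Omega_F)$ has a basis that is linearly independent at a general point of $F$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By generic base change, for (1) it suffices to see that each $f_*\O(nE)$ has rank one. Otherwise, by GAGA, a twist of it by an ample line bundle has two generically independent sections. Their ratio is a meromorphic function on $X$ that is not constant on the general fibre.

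For (2), choose a maximal family of global forms $\alpha_1,\dots,\alpha_e$ that are generically independent in $\Omega_{X/Y}$. They remain generically independent on $F$. By Cramer's rule, every global form is congruent modulo $f^*\Omega_Y$ to a combination of them with meromorphic coefficients. These coefficients are constant on $F$.
\end{proof}

\section{Factorisation through curves}\label{s:curves}

For a representation into $\SL_2(K)$, the Higgs field has trace zero and its eigenvalues are $\pm\omega$. Theorem~\ref{t:rank2} is therefore a special case of the following.

\begin{Theorem}\label{t:curve}
Let $X$ be any proper manifold and let $\rho$ be almost simple of spectral rank one. Then a connected finite \'etale cover $X_1$ of $X$ has a fibration onto a curve $C$ of genus at least $2$ such that $\rho|_{\pi_1(X_1)}$ factors through $\pi_1(C)$.
\end{Theorem}
\begin{proof}
Replace $X$ by a finite \'etale cover on which $\rho$ has torsion-free image. Let $X'\to X$ be an alteration on which $\rho$ is split. Since $\det\rho=1$, we have $\sum n_i\omega_i=0$. So there are at least two eigenforms, and the projector $P=P_1$ is neither $0$ nor $1$.

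\emph{Step 1: After a modification of $X'$, there is a non-constant morphism $\varphi:X'\to\P^1$ such that $P$ is holomorphic along its general fibre.}

Suppose first that all $\omega_i-\omega_j$ are constant multiples of one form $\alpha\neq0$. Modify $X'$ so that the preimage of the zero locus of $\alpha$ is a simple normal crossings divisor. By Lemma~\ref{l:projectors}, this preimage contains the polar set of $P$. The polar set is non-empty, since otherwise Lemma~\ref{l:liouville} would make $P$ an endomorphism of the irreducible representation $\rho|_{\pi_1(X')}$. Proposition~\ref{p:oneform} now gives $\varphi$.

Otherwise, two of the differences, say $\alpha$ and $\beta$, are linearly independent over $K$. As the spectral rank is one, $\alpha=\varphi\beta$ for a non-constant meromorphic function $\varphi$. After a modification, $\varphi$ is a morphism. Both forms are closed, so $d\varphi\wedge\beta=0$, as in the theorem of Castelnuovo--de Franchis. Thus all $\omega_i-\omega_j$ pull back to zero on the general fibre. Apply Lemma~\ref{l:vertical} to the Stein factorisation of $\varphi$, and then Lemma~\ref{l:projectors}.

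\emph{Step 2: Factorisation on $X'$.}

Let $X'\to C'$ be the fibration obtained from $\varphi$ by Stein factorisation. By Lemma~\ref{l:liouville}, $P$ decomposes $\rho$ on the general fibre. By Corollary~\ref{c:descent}, $\rho|_{\pi_1(X')}$ factors through $\pi_1(C')$. In particular, its Higgs field is pulled back from $C'$. So at a general point, $d\varphi$ lies in the line spanned by the eigenvalues of $\theta_\rho$.

\emph{Step 3: Descent to $X$.}

This line is already defined on $X$. Where $X'\to X$ is finite \'etale, it thus contains the differentials of all branches of $\varphi$, and hence those of their elementary symmetric functions. These are meromorphic functions on $X$, and at least one of them, $\psi$, is non-constant. On $X'$ we have $d\varphi\wedge d\psi=0$.

Let $X_2\to X$ be a modification on which $\psi$ is a morphism, and let $f:X_2\to C$ be the associated fibration. Choose a proper manifold $X_3$ that is generically finite over $X$ and dominates both $X_2$ and $X'$. Since $d\varphi\wedge d\psi=0$, the components of a general fibre of $X_3\to C$ map to points of $C'$. So $\rho$ is trivial on them. One of them surjects onto the corresponding fibre of $f$, on which $\rho$ therefore has finite image. By Lemma~\ref{l:descent}, $\rho|_{\pi_1(X_2)}$ comes from a representation of $\pi_1(C)$. This has infinite non-abelian image, so $C$ has genus at least $2$.

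Finally, the fibres of $X_2\to X$ are connected and $\rho$ is trivial on them. None of their components can surject onto $C$, so $f$ contracts them. The image of $X_2$ in $X\times C$ is then finite of degree one over the normal space $X$. It is thus the graph of a morphism $X\to C$. As $\pi_1(X_2)\to\pi_1(X)$ is surjective, this morphism has the required property.
\end{proof}

We now show that the hypothesis on the Higgs field is needed. The construction is a $p$-adic version of the Schottky threefolds of complex geometry \cite{Nor}.

\begin{Example}\label{e:schottky}
Let $\P^3$ be the projective space of $2\times2$-matrices. Let $\mathcal D\subseteq\P^3$ be the open subspace of those $[M]$ with $vM\neq0$ for all non-zero row vectors $v\in\Q_p^2$. It contains $\PGL_2$ as a dense Zariski open subspace, so it is connected.

Sending $[M]$ to the class of the norm $v\mapsto\|vM\|$ defines a $\PGL_2(\Q_p)$-equivariant map to the Bruhat--Tits tree. The preimage of a finite subtree is quasi-compact, and is relatively compact in the preimage of a larger one. Let $\Lambda\subseteq\PGL_2(\Q_p)$ be a torsion-free cocompact lattice, so $\Lambda$ is a non-abelian free group. As for Mumford curves \cite{Mus}, the quotient $X=\Lambda\backslash\mathcal D$ is a proper manifold. Its fundamental group surjects onto $\widehat\Lambda$. This gives families of Zariski dense representations into $\SL_2(\Z_p)$. Their Higgs fields are zero, because they are locally trivial for the analytic topology.

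None of them comes from a projective variety, even in the sense of Theorem~\ref{t:algebraic}. Indeed, for invertible $M$, the line through $[M]$ and $[M']$ lies in $\mathcal D$ whenever $M'M^{-1}$ has no left eigenvector in $\Q_p^2$. This is a non-empty open condition on $M'$. So the rational curves through a general point of $X$ lie in no proper closed analytic subset. The same then holds on every modification of a finite \'etale cover. A smooth projective variety dominated by such a space has a point as its maximal rationally connected quotient, and is therefore simply connected \cite[Chapters 4--5]{Deb}.
\end{Example}

\section{Representations of arbitrary rank}\label{s:higher}

When the spectral rank exceeds one, different components of the polar set are leaves of different forms. We separate them on the Albanese image.

\subsection{Abeloid varieties}
The following is essentially due to Li and Hansen--Li.

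\begin{Proposition}\label{p:albanese}
Let $X$ be a proper manifold with projective reduction. Then every alteration of $X$ has projective reduction. Moreover, there is a morphism $h:X\to A$ to an abeloid variety for which $H^0(A,\Omega_A)\to H^0(X,\Omega_X)$ is surjective.
\end{Proposition}
\begin{proof}
A coherent ideal extends to any formal model, and the formal blow-up is projective over that model. A finite algebra extends to a finite algebra on the model: take $\O+p^N\mathcal L$ for a coherent lattice $\mathcal L$ and $N\gg0$. This proves the first claim.

We use two results on smooth proper spaces with projective reduction. The first is that $\uP_X^0$ is proper \cite{Li}, hence an abeloid variety of dimension $h^{0,1}(X)$. The second is that $h^{1,0}(X)=h^{0,1}(X)$ \cite{HL}. The latter is stated over discretely valued fields with perfect residue field, and extends to $K$ by the spreading out of \cite[\S13]{BMS}. Namely, that construction realises $X$ in a connected smooth proper family over such a field, obtained from a versal deformation of the special fibre. All its classical fibres have projective reduction, and its Hodge numbers are constant.

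Let $A$ be the dual of $\uP_X^0$. The Poincar\'e bundle gives a morphism $h:X\to A$ that induces $\uP_A^0\cong\uP_X^0$ \cite[\S4]{HL}. By Kummer theory, $H^1_{\et}(A,\Q_p)\to H^1_{\et}(X,\Q_p)$ is injective. Both sides have dimension $2h^{0,1}(X)$, so it is bijective. The claim follows from the functorial Hodge--Tate surjection $H^1_{\et}(X,\Q_p)\otimes K\to H^0(X,\Omega_X)$.
\end{proof}

\begin{Lemma}\label{l:flat}
Let $Z$ be an irreducible reduced closed subspace of dimension $e$ of an abeloid variety $A$. Assume that its tangent spaces at general points all equal one subspace $\mathfrak b\subseteq\Lie A$. Then $Z$ is smooth, with tangent space $\mathfrak b$ everywhere.
\end{Lemma}
\begin{proof}
Use logarithmic coordinates near a general point $z\in Z$. The linear functions that vanish on $\mathfrak b$ have zero differential on $Z$, so they are constant near $z$. Hence $Z$ contains $z+B$, where the subgroup $B$ is the exponential of a small ball in $\mathfrak b$. For $b\in B(K)$, the intersection of $Z$ and $Z+b$ has dimension $e$, so $Z+b=Z$. The singular locus of $Z$ is thus stable under $B(K)$. Having dimension less than $e$, it is empty.
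\end{proof}

\subsection{The projectors have no horizontal poles}

\begin{Theorem}\label{t:horizontal}
Let $f:X\to Y$ be an algebraic reduction. Assume that all holomorphic one-forms on $X$ are pulled back along a morphism $h:X\to A$ to an abeloid variety. Then the spectral projectors of any split representation are holomorphic along the general fibre of $f$.
\end{Theorem}
\begin{proof}
Let $D$ be the polar set of one of the projectors, and suppose that $D$ dominates $Y$. Let $S\subseteq Y\times A$ be the image of $\Phi=(f,h)$.

By Lemma~\ref{l:projectors}, each component of $D$ lies in the zero locus of a non-zero form $\alpha=h^*\bar\alpha$. Such a component cannot dominate $S$. Otherwise generic smoothness would show that $\bar\alpha$ pulls back to zero on the smooth locus of $S$, and then $\alpha=0$. So $\Phi(D)\neq S$.

Choose an irreducible component $T$ of $\Phi(D)$ that dominates $Y$. By Proposition~\ref{p:purity}, it has codimension one in $S$. Write $T=\Phi(D_1)$ for a component $D_1$ of $D$, and let $\alpha=h^*\bar\alpha\neq0$ vanish on $D_1$. Let $E$ be the union of the divisorial components of $\Phi^{-1}(T)$.

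Let $F=F_y$ be a very general fibre. Since $D_1$ dominates $Y$, Lemma~\ref{l:vertical} shows that $\alpha$ has non-zero pullback to $F$. Let $\mathfrak b\subseteq\Lie A$ be the annihilator of the forms whose pullback to $F$ is zero, and let $e=\dim\mathfrak b$. By Lemma~\ref{l:fibre}.(2), the differential of $h|_F$ has image $\mathfrak b$ at a general point. By Lemma~\ref{l:flat}, the image
\[
Z=h(F)=S_y
\]
is a proper manifold of dimension $e$ with tangent spaces $\mathfrak b$. As $\bar\alpha|_{\mathfrak b}\neq0$, the form $\bar\alpha$ vanishes nowhere on $Z$.

The subset $T_y=h(D_1\cap F)$ of $Z$ has dimension $e-1$. Let $\Delta$ be a component of this dimension. Then $\bar\alpha$ pulls back to zero on its smooth locus, so its general tangent space is $\mathfrak b\cap\ker\bar\alpha$. By Lemma~\ref{l:flat} again, $\Delta$ is a smooth divisor in $Z$.

Lemma~\ref{l:primitive} gives a formal primitive $g$ of $\bar\alpha|_Z$ that vanishes on $\Delta$. Since $dg$ vanishes nowhere, $g$ generates $\O_Z(-\Delta)$. By Lemma~\ref{l:function}, there is a non-constant meromorphic function on $Z$ with poles only along $\Delta$.

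Its pullback to $F$ is non-constant and has poles in $F\cap\Phi^{-1}(T)$. The components of $\Phi^{-1}(T)$ outside $E$ meet the general fibre in codimension at least two. So the poles lie in $E\cap F$. This contradicts Lemma~\ref{l:fibre}.(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
Let $X'\to X$ be an alteration on which $\rho$ is split. Since $a(X')=a(X)$, the Stein factorisation of $X'\to Y$ gives an algebraic reduction $X'\to Y'$. Proposition~\ref{p:albanese} allows us to apply Theorem~\ref{t:horizontal} to it.

Let $F$ be a very general fibre of $f$, and let $F'\to F$ be a fibre of $X'\to Y'$ above it. The projectors $P_1,\dots,P_r$ are holomorphic along $F'$. By Lemma~\ref{l:liouville}, they decompose $\rho|_{\pi_1(F')}$ into summands $\sigma_i$ of ranks $n_i$. The Higgs field of $\sigma_i$ has the single eigenvalue $\omega_i|_{F'}$.

Let $F_1\to F$ be the finite \'etale cover corresponding to the image of $\pi_1(F')$. Then the $\sigma_i$ are representations of $\pi_1(F_1)$. The map $F'\to F_1$ is surjective and generically \'etale, so $\theta_{\sigma_i}-n_i^{-1}\tr\theta_{\sigma_i}$ is nilpotent on $F_1$. After enlarging $F_1$, each $\det\sigma_i$ takes values close enough to $1$ to have a continuous $n_i$-th root $\chi_i$. The Higgs field of this character is $n_i^{-1}\tr\theta_{\sigma_i}$. Now set $\rho_i=\chi_i^{-1}\otimes\sigma_i$.
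\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:algebraic}]
Pass to a finite \'etale cover on which $\rho$ has torsion-free image. Then pass to a modification $X_2$ with an algebraic reduction $X_2\to Y$ for which $Y$ is smooth. The Higgs field has trace zero and is not nilpotent, so $r\geq2$. By Theorem~\ref{t:structure}, an open subgroup of the fundamental group of a very general fibre acts reducibly. Corollary~\ref{c:descent} gives the factorisation.

In particular, $\rho$ is trivial on the fibres. Under the additional hypothesis, the very general fibre must then be a point. Hence $a(X)=\dim Y=\dim X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hitchin}]
The algebraic reduction is the map to a point, so Theorem~\ref{t:structure} shows that the condition is necessary.

Conversely, suppose that $b=\prod(t-\omega_i)^{n_i}$ on a connected Galois cover $X_1\to X$ with group $Q$. Then $Q$ permutes the $\omega_i$ and preserves their multiplicities. By taking direct sums, it suffices to realise the product over a single orbit $Q\omega$. The form $\omega$ descends to the quotient $X_\omega$ of $X_1$ by its stabiliser. By \cite[Theorem 1.2]{Heu24}, it is the Higgs field of a character $\chi$ of $\pi_1(X_\omega)$. The representation of $\pi_1(X)$ induced from $\chi$ restricts on $X_1$ to the sum of the conjugates of $\chi$. Its Higgs field therefore has characteristic polynomial $\prod_{\omega'\in Q\omega}(t-\omega')$.
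\end{proof}

\end{document}
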